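\documentclass{article}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calP}{\mathcal P}
\newcommand{\calE}{\mathcal E}
\newcommand{\calD}{\mathcal D}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calL}{\mathcal L}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\epsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\smat}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\title{Cusps with a fixed denominator on noncongruence modular curves with an application to modular symbols}
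\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the geodesics joining two fractions with the same denominator $q$ represent every element of any given finite quotient of the fundamental group of the modular curve $X(N)$. This holds for every sufficiently large prime $q$, and for every sufficiently large $q$ in a wide class of composite numbers, with no averaging over $q$. We also prove that modular symbols with denominator $q$ generate the integral homology of the corresponding cover of $X(N)$, and deduce a non-vanishing theorem modulo primes for twisted $L$-values.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of results}

In this paper we study which cusps of a modular curve, congruence or not, contain a fraction $a/q$ with a given denominator. For a congruence subgroup of $\SL_2(\Z)$ the cusp of $a/q$ is determined by $a$ and $q$ modulo the level. For a noncongruence subgroup it depends on the whole continued fraction of $a/q$. The best known instance is the value of a modular symbol modulo an integer $n$. Mazur and Rubin have conjectured that, barring congruence obstructions, these values become equidistributed as $a$ varies and $q\to\infty$; see \cite{MR} and \cite[Conjecture B]{LS}. A more basic problem is whether the symbols with one large denominator generate the integral homology. We answer this affirmatively, for congruence and noncongruence curves alike, and show that in a finite quotient a single symbol always suffices.

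Fix an integer $N\geq 3$. Let $\Delta$ be the normal subgroup of $\SL_2(\Z)$ generated by $\smat1N01$. It lies in the principal congruence subgroup $\Gamma(N)$, and $\Gamma(N)/\Delta$ is the fundamental group of the compact curve $X(N)$. We work with the following data.
\begin{itemize}
  \item $\Gamma$ is a normal subgroup of finite index in $\Gamma(N)$ which contains $\Delta$. We write $G=\Gamma(N)/\Gamma$, and $X_\Gamma$ for the associated compact curve.
  \item $R\geq1$ is a real number, and the denominator $q$ lies in
  \[
  \calQ_R=\Big\{q\geq 1:\ \sum_{p\mid q}p^{-1/2}\leq R\Big\}.
  \]
  \item The numerators lie in $A_q=\{a\in\Z:\ \gcd(a,q)=1,\ a\equiv1 \bmod N\}$.
\end{itemize}
The set $\calQ_R$ contains every integer with at most $R$ distinct prime factors, and has lower density at least $1-1/R$. Section \ref{summary} explains the role of these conditions.

Our main result is the following.

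\begin{theorem}\label{thmcusps}
For all but finitely many $q\in\calQ_R$ the following holds. For every $\gamma\in\Gamma(N)$ there exist $a,b\in A_q$ such that $\gamma(a/q)$ and $b/q$ are equivalent under $\Gamma$. The number of exceptional $q$ is effectively bounded in terms of $N$, $|G|$ and $R$.
\end{theorem}

Congruence conditions confine the fractions $a/q$, $a\in A_q$, to a set of $|G|$ cusps of $X_\Gamma$ on which $G$ acts simply transitively. By the theorem they occupy at least $|G|^{1/2}$ of these cusps. When $|G|=2$ they therefore occupy both, which is a local-global principle for denominators.

Let $\{r,s\}$ denote the class of the geodesic between two cusps $r$ and $s$. Taking $G=H_1(X(N),\Z/n\Z)$ we get,

\begin{corollary}\label{corsymbols}
Let $n\geq1$. For all but finitely many $q\in\calQ_R$, every class in $H_1(X(N),\Z/n\Z)$ is equal to $\{a/q,b/q\}$ for some $a,b\in A_q$.
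\end{corollary}

Equidistribution of modular symbols modulo $n$ is known on average over the denominator, by work of Lee and Sun \cite{LS} and of Constantinescu and Nordentoft \cite{CN}. The latter authors also treat individual denominators in certain Eisenstein cases. Stevens \cite{Stevens} and Ash and Stevens \cite{AS} used symbols whose denominators run over an infinite set of primes to obtain non-vanishing of $L$-values modulo primes. The generation of homology by symbols with prescribed denominators was taken up by Kim and Sun \cite{KS}. For $q=p^k$, with $p$ fixed and $k$ large, the recent preprint \cite{cusp} proves a covering theorem for cusps and applies it to the generation of homology. It obtains equidistribution along $p^k$ conditionally. Our results place no such multiplicative structure on $q$, and in particular they include prime denominators.

The same method controls integral homology, and so all primes at once.

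\begin{theorem}\label{thmhomology}
For all but finitely many $q\in\calQ_R$, the group $H_1(X_\Gamma,\Z)$ is generated by the classes $\{a/q,b/q\}$ with $a,b\in A_q$ and $a/q$, $b/q$ equivalent under $\Gamma$.
\end{theorem}

For a newform and a single denominator, the variance of the real-valued symbols is computed in \cite{BFKMMS} when $q$ is prime, and a central limit theorem is proved in \cite{CLT}. Such results do not detect whether all the symbols are divisible by a small prime. We also note that $\Gamma$ is a noncongruence group whenever $G$ is nontrivial (Lemma \ref{lemwohl}).

Finally we apply Theorem \ref{thmhomology} to $L$-values. Let $E/\Q$ be an elliptic curve. For a primitive Dirichlet character $\chi$ let $\calL(E,\chi)$ be the algebraic part of $L(E,\chi,1)$, normalized as in Section \ref{classical}.

\begin{theorem}\label{thmL}
There is a constant $q_0(E)$ with the following property. Let $q>q_0(E)$ be prime, and let $\p$ be any maximal ideal of $\Z[e^{2\pi i/(q-1)}]$ not containing $q-1$. Then there are nontrivial characters $\chi$ modulo $q$, of both parities, with $\calL(E,\chi)\not\equiv 0 \bmod \p$.
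\end{theorem}

\subsection{About the proof}

We do not estimate any sum over the numerators. Instead we compare two denominators, and show that they cannot both be exceptional if they are congruent modulo all small primes and meet the same cusps.

\subsubsection{Changing the denominator}

Write a numerator as $a\equiv y/x \bmod Nq$. The geodesic from $\infty$ to $a/q$ can then be broken into two pieces, one depending only on $q \bmod x$ and the other only on $q\bmod Ny$. For modular symbols this is the reciprocity law for additive twists, in the spirit of \cite{Bettin} and \cite{Nordentoft}. We cannot control both pieces at once. However, if $q\equiv q'\bmod Ny$, the second piece is the same for $q$ and $q'$ and cancels exactly (Lemma \ref{lemtransfer}).

\subsubsection{The separating prime}

Let $\ell$ be the least prime not dividing $Nqq'(q-q')$. We take $x=\ell t$, where $t$ and $y$ are products of smaller primes modulo which $q$ and $q'$ agree. The two remaining pieces then differ by a translation $z\mapsto z+\beta$, where $\beta$ has denominator $\ell$. A form of Ihara's lemma (Proposition \ref{propihara}) says that this translation moves cusps of $X_\Gamma$ in every possible way. To use it we need products of primes less than $\ell$ in prescribed residue classes, to moduli of size $\ell^{O(1)}$. The large sieve provides them once a few primes are kept out of the moduli, and unipotent matrices give us the freedom to do so.

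\subsubsection{The case of an elliptic curve}

Let $[r]$ be the modular symbol of an elliptic curve, reduced modulo $n$, and let $Z_q$ be the set of values $[a/q]$. Suppose that $Z_q-Z_q\neq\Z/n\Z$ for infinitely many primes $q$. Then two of them, $q$ and $q'$, have $Z_q=Z_{q'}$ and are congruent modulo $N$ and all small primes. For the numerators $a$ and $a'$ attached to a pair $(x,y)$ as above we have
\[
[a'/q']-[a/q]=[k/x+\beta]-[k/x],
\]
where $k\equiv -y/q \bmod x$. The right side takes every value modulo $n$, while the left side lies in $Z_q-Z_q$. This is a contradiction.

\subsection{About the paper}

\subsubsection{Summary of conditions}
\label{summary}

Every subgroup of finite index in $\SL_2(\Z)$ contains a group $\Gamma$ of our type for some $N$. One intersects its normal core with $\Gamma(N)$, where $N\geq3$ is chosen so that $\smat1N01$ lies in the core. The condition $a\equiv1\bmod N$ makes our geodesics closed on $X(N)$.

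The condition $q\in\calQ_R$ ensures that most primes less than $\ell$ are coprime to $q$. We do not know how to remove it for reduced fractions. If the fractions need not be reduced, then Theorems \ref{thmcusps} and \ref{thmhomology} hold for every large integer $q$, since such an integer has a large prime power divisor.

Our results stop short of the equidistribution conjectured by Mazur and Rubin. For $|G|>2$ we do not prove that each of the $|G|$ cusps contains a fraction $a/q$. Also, since the proof plays one denominator against another, it gives no effective bound for the largest exception.

\subsubsection{Outline of the paper}

Section \ref{notation} fixes notation and states the results that we quote. Section \ref{changing} contains the identity comparing two denominators, and Section \ref{ihara} our form of Ihara's lemma. In Section \ref{construction} we construct the pairs $(x,y)$. The theorems are proved in Section \ref{mainresults}, which ends with their statement for elliptic curves.

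\section{Notation}
\label{notation}

We put $T=\smat1101$, $S=\smat0{-1}10$ and $n(\beta)=\smat1\beta01$. For a matrix $h$ we let $\|h\|$ be the sum of the absolute values of its entries. This norm is submultiplicative, and $\|h^{-1}\|=\|h\|$ on $\SL_2$. The letters $p$ and $\ell$ denote primes. For $\ell\nmid M$ we write
\[
\Lambda(M)=\ker\big(\SL_2(\Z[1/\ell])\to\SL_2(\Z/M\Z)\big).
\]
For distinct positive integers $q$ and $q'$ we let $\ell(q,q')$ be the least prime not dividing $Nqq'(q-q')$.

\subsection{Loops on $X(N)$}

Let $\Pi=\Gamma(N)/\Delta$, and write $[\gamma]$ for the image of $\gamma\in\Gamma(N)$ in $\Pi$. Every unipotent element of $\Gamma(N)$ is conjugate in $\SL_2(\Z)$ to a power of $T^N$, and so lies in $\Delta$.

We regard a pair $(a,q)$ of coprime integers as a column vector representing the cusp $a/q$. If two such vectors satisfy $v\equiv v'\bmod N$, then $v'=\gamma v$ for some $\gamma\in\Gamma(N)$. The stabilizer of $v$ is unipotent, so
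\[
\delta(v',v)=[\gamma]\in\Pi
\]
is well defined. For $\gamma_1,\gamma_2\in\Gamma(N)$ we have
\begin{equation}\label{eqdelta}
\delta(\gamma_1v',\gamma_2v)=[\gamma_1]\,\delta(v',v)\,[\gamma_2]^{-1}.
\end{equation}
As $N\geq3$, the cusps of $v$ and $v'$ are equivalent under $\Gamma$ exactly when $v'\in\Gamma v$, that is, when $\delta(v',v)\in\Gamma/\Delta$. The group $\Gamma$ acts freely on the upper half plane and its cusp stabilizers generate $\Delta$. Hence $H_1(X_\Gamma,\Z)$ is the abelianization of $\Gamma/\Delta$. For $v'\in\Gamma v$ the modular symbol $\{v,v'\}$ is the image of $\delta(v',v)$ in this group.

\subsection{Results used}

We need three facts about $\SL_2$ and two from sieve theory.

\begin{fact}[Mennicke \cite{Mennicke}, Serre \cite{Serre70}]\label{factcsp}
Every subgroup of finite index in $\SL_2(\Z[1/\ell])$ contains $\Lambda(M)$ for some $M$ prime to $\ell$.
\end{fact}

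\begin{fact}[{\cite[Chapter II, \S1]{Trees}}]\label{facttree}
The group $\SL_2(\Z_\ell)$ is a maximal subgroup of $\SL_2(\Q_\ell)$. Let $\ell\nmid M$ and $\alpha=\smat\ell001$. Then $\Lambda(M)$ is the amalgam of $\Gamma(M)$ and $\alpha^{-1}\Gamma(M)\alpha$ along their intersection $\Gamma(M)\cap\Gamma_0(\ell)$.
\end{fact}

\begin{fact}[Beyl \cite{Beyl}]\label{factschur}
The group $H^2(\SL_2(\Z/m\Z),\Q/\Z)$ has order $2$ if $4\mid m$, and is trivial otherwise.
\end{fact}

We apply Fact \ref{factschur} through the inflation-restriction sequence
\begin{equation}\label{eqinfres}
\mathrm{Hom}(W,\Q/\Z)\longrightarrow\mathrm{Hom}(U,\Q/\Z)^W\longrightarrow H^2(W/U,\Q/\Z),
\end{equation}
which is exact for any normal subgroup $U$ of a group $W$.

\begin{fact}[The large sieve {\cite[Theorem 7.13]{IK}}]\label{factsieve}
For complex numbers $c_n$,
\[
\sum_{f\leq Q}\ \sum_{\substack{\chi \bmod f\\ \mathrm{primitive}}}\Big|\sum_{n\leq Y}c_n\chi(n)\Big|^2\leq (Q^2+Y)\sum_{n\leq Y}|c_n|^2 .
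\]
\end{fact}

\begin{fact}[Iwaniec \cite{Iwaniec}]\label{factjacobsthal}
There is an absolute constant $C$ with the following property. Given $r\geq2$ primes and one residue class modulo each, any interval of length $C(r\log r)^2$ contains an integer lying in none of these classes.
\end{fact}

\section{Changing the denominator}
\label{changing}

We call a pair of positive integers $(x,y)$ \emph{admissible for $q$} if
\[
x\equiv y\equiv1\bmod N,\qquad \gcd(x,y)=\gcd(xy,q)=1.
\]
Given such a pair, choose an integer $k$ with
\begin{equation}\label{eqk}
k\equiv0\bmod N,\qquad qk\equiv-y\bmod x,
\end{equation}
and put $a=(y+qk)/x$. Then $ax-qk=y$, so $a\in A_q$ and $\gcd(k,x)=1$. We define
\[
v_q(x,y)=(a,q),\qquad w_q(x,y)=(k,x).
\]
Another choice of $k$ multiplies both vectors by a power of $T^N$. Their $\Delta$-orbits are therefore well defined.

\begin{lemma}\label{lemtransfer}
Let $(x,y)$ be admissible for $q$ and $q'$, and suppose $q\equiv q'\bmod Ny$. Then
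\[
\delta\big(v_{q'}(x,y),v_q(x,y)\big)=\delta\big(w_{q'}(x,y),w_q(x,y)\big).
\]
\end{lemma}

\begin{proof}
Let $a',k'$ be the integers attached to $q'$. The matrices $P=\smat akqx$ and $P'=\smat{a'}{k'}{q'}x$ both have determinant $y$. It is enough to show that $\gamma=P'P^{-1}$ lies in $\Gamma(N)$, since $\gamma$ carries each column of $P$ to the corresponding column of $P'$. We have
\[
y\gamma=\begin{pmatrix} a'x-k'q & k'a-a'k\\ x(q'-q) & ax-q'k\end{pmatrix}
=\begin{pmatrix} y+k'(q'-q) & k'a-a'k\\ x(q'-q) & y+k(q-q')\end{pmatrix}.
\]
Moreover
\[
x(k'a-a'k)=y(k'-k)+kk'(q-q')\equiv0\bmod Ny,
\]
and $x$ is invertible modulo $Ny$. Thus $y\gamma\equiv\smat y00y\bmod Ny$, as required.
\end{proof}

If also $q\equiv q'\bmod x$ we may take $k'=k$. This gives,

\begin{corollary}\label{corstable}
Let $(x,y)$ be admissible for $q$, and suppose $q\equiv q'\bmod Nxy$. Then $v_q(x,y)$ and $v_{q'}(x,y)$ lie in the same $\Delta$-orbit.
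\end{corollary}

\section{A form of Ihara's lemma}
\label{ihara}

In this section $\ell$ is an odd prime not dividing $N$, and $\beta$ is a rational number with denominator exactly $\ell$. We write
\[
h^*=n(\beta)\,h\,n(-\beta).
\]
If $h\in\Gamma(N\ell^2)$ then $h^*\in\Gamma(N)$. We shall show that the images of $h$ and $h^*$ in $G$ are independent.

The use of the congruence subgroup property for this purpose goes back to Ihara \cite{Ihara} and Ribet \cite{Ribet}, and for noncongruence groups to Serre \cite{Thompson} and Berger \cite{Berger}. Invariant characters of congruence subgroups are treated in a similar way by Calegari, Dimitrov and Tang \cite{CDT}. We give a full proof, since we need the statement on deep congruence subgroups and with no primes excluded.

\subsection{Preliminaries}

We begin with the classical theorem of Fricke and Wohlfahrt \cite{Wohlfahrt}.

\begin{lemma}\label{lemwohl}
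For every multiple $M$ of $N$ we have $\Delta\,\Gamma(M)=\Gamma(N)$.
\end{lemma}

\begin{proof}
By induction it suffices to show that, for each prime $p$, the $\SL_2(\Z)$-conjugates of $T^M$ generate $\Gamma(M)/\Gamma(Mp)$. If $p\nmid M$ this quotient is $\SL_2(\F_p)$, which is generated by $T^M$ and $ST^MS^{-1}$. If $p\mid M$, the map $1+MY\mapsto Y$ identifies it with the matrices of trace zero over $\F_p$. These are spanned by the conjugate matrices $\smat0100$, $\smat00{-1}0$ and $\smat{-1}1{-1}1$.
\end{proof}

Consider homomorphisms from congruence subgroups to a fixed group. We write $\phi\sim\phi'$ if $\phi$ and $\phi'$ agree on some $\Gamma(M)$. For an invertible rational matrix $s$ we put $\phi^s(\gamma)=\phi(s\gamma s^{-1})$. This is again defined on a congruence subgroup, and $\phi\sim\phi'$ implies $\phi^s\sim\phi'^s$.

\begin{lemma}\label{leminvariant}
Let $\phi:\Gamma(N)\to\Q/\Z$ be a homomorphism with $\phi^s\sim\phi$ for all $s\in\Lambda(N)$. Then $\phi\sim0$.
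\end{lemma}

\begin{proof}
Let $\alpha$ be as in Fact \ref{facttree} and put $\phi'(\gamma)=\phi(\alpha^{-1}\gamma\alpha)$. Since $\alpha$ normalizes $\Lambda(N)$, we have $\phi'^s\sim\phi'$ for $s\in\Gamma(N)$. The restriction of $\phi'$ to $\Gamma(N\ell)$ has only finitely many conjugates under $\Gamma(N)$. Hence its restriction to some $\Gamma(M\ell^e)$, with $N\mid M$ and $\ell\nmid M$, is invariant under $\Gamma(N)$. Now $\Gamma(M)/\Gamma(M\ell^e)=\SL_2(\Z/\ell^e\Z)$ and $\ell$ is odd. By Fact \ref{factschur} and \eqref{eqinfres} this restriction extends to $\Gamma(M)$. Conjugating back we get a homomorphism
\[
\phi_1:\alpha^{-1}\Gamma(M)\alpha\to\Q/\Z,\qquad \phi_1\sim\phi.
\]

Let $\psi=\phi-\phi_1$ on $\Gamma(M)\cap\Gamma_0(\ell)$. After enlarging $M$ and $e$ we may assume that $\psi$ vanishes on $\Gamma(M\ell^e)$. Then $\psi$ factors through the image of $\Gamma(M)\cap\Gamma_0(\ell)$ in $\SL_2(\Z/\ell^e\Z)$, which is also the image of $\Gamma_0(\ell)$. Thus $\psi^s=\psi$ for every $s\in\Gamma_0(\ell)$.

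Such an $s$ normalizes both $\Gamma(M)$ and $\alpha^{-1}\Gamma(M)\alpha$. We have just seen that the homomorphisms $\phi^s-\phi$ and $\phi_1^s-\phi_1$ on these two groups agree on the intersection. By Fact \ref{facttree} they come from a homomorphism $\Lambda(M)\to\Q/\Z$. Its image is finite, because $\Lambda(M)$ is finitely generated, so Fact \ref{factcsp} gives $\phi^s\sim\phi$. Since $\Gamma(N)\Gamma_0(\ell)=\SL_2(\Z)$, we now have $\phi^s\sim\phi$ for all $s\in\SL_2(\Z)$.

It follows that the restriction of $\phi$ to $\Gamma(m)$ is invariant under $\SL_2(\Z)$, for some multiple $m$ of $12N$. Every character of $\SL_2(\Z)$ is trivial on $\Gamma(12)$. So by Fact \ref{factschur} and \eqref{eqinfres} there is at most one nonzero invariant homomorphism $\Gamma(m)\to\Q/\Z$. We can write one down, namely
\[
1+m\begin{pmatrix}a&b\\c&d\end{pmatrix}\longmapsto\frac{a+b+c}2 .
\]
Its invariance under $S$ and $T$ follows directly from $a\equiv d\bmod 2$. This homomorphism vanishes on $\Gamma(2m)$, and hence so does $\phi$.
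\end{proof}

\subsection{Independence}

\begin{proposition}\label{propihara}
Let $M$ be a multiple of $N\ell^2$. The homomorphism $\Gamma(M)\to G\times G$ sending $h$ to the images of $h$ and $h^*$ is surjective.
\end{proposition}

\begin{proof}
The group of all $h^*$ contains $\Gamma(M\ell^2)$. So by Lemma \ref{lemwohl} the image surjects onto each factor. Suppose that it is not all of $G\times G$. By Goursat's lemma there is a finite simple group $G_0$, and there are surjections $\phi_1,\phi_2:\Gamma(N)\to G_0$ trivial on $\Gamma$, with
\[
\phi_1(h)=\phi_2(h^*)\qquad\text{for all } h\in\Gamma(M).
\]
By Lemma \ref{lemwohl}, $\phi_1$ remains surjective on every congruence subgroup of $\Gamma(N)$.

Let $\Sigma$ be the group of $s\in\Lambda(N)$ for which there exists $g_s\in G_0$ with $\phi_1^s\sim g_s\phi_1g_s^{-1}$. It contains $\Gamma(N)$, with $g_s=\phi_1(s)$. It also contains $n(-\beta)\Gamma(N)n(\beta)$, with $g_s=\phi_2(s^*)$. The closure of $\Sigma$ in $\SL_2(\Q_\ell)$ therefore contains $\SL_2(\Z_\ell)$, together with the matrix $n(-\beta)\smat10N1n(\beta)$, which has the entry $-N\beta^2\notin\Z_\ell$. By Fact \ref{facttree}, $\Sigma$ is dense in $\SL_2(\Q_\ell)$. Thus for each $s\in\Lambda(N)$ there is $s'\in\Sigma$ with $s'^{-1}s\in\Lambda(N)\cap\SL_2(\Z_\ell)=\Gamma(N)$. Hence $\Sigma=\Lambda(N)$.

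If $G_0$ is nonabelian, its center is trivial and $g_s$ is unique. Then $s\mapsto g_s$ is a homomorphism $\Lambda(N)\to G_0$ extending $\phi_1$, and Fact \ref{factcsp} shows that $\phi_1$ is trivial on a congruence subgroup. If $G_0$ is abelian we embed it in $\Q/\Z$, and Lemma \ref{leminvariant} gives the same conclusion. In both cases we have a contradiction.
\end{proof}

\subsection{Bounds}

We need to realize the independence with matrices of size polynomial in $\ell$.

\begin{lemma}\label{lemgenerators}
For $L\geq2$ the group $\Gamma(L)$ is generated by matrices of norm $O(L^6)$.
\end{lemma}

\begin{proof}
We lift an element of $\SL_2(\Z/L\Z)$ as follows. By the Chinese remainder theorem its bottom row lifts to a coprime pair $(c,d)$ with $1\leq c\leq L$ and $0\leq d<L^2$. Complete this to a matrix in $\SL_2(\Z)$ with entries at most $L^2$ in absolute value. Then multiply on the left by $T^j$, $0\leq j<L$, to correct the top row. We get coset representatives for $\Gamma(L)$ of norm $O(L^3)$, and we represent the trivial coset by $1$. By Schreier's lemma $\Gamma(L)$ is generated by matrices $rSr'^{-1}$ and $rTr'^{-1}$, with $r$ and $r'$ among these representatives.
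\end{proof}

\begin{corollary}\label{corbounds}
There is an integer $A\geq1$, depending only on $N$ and $|G|$, such that the homomorphism $\Gamma(N^2\ell^2)\to G\times G$ of Proposition \ref{propihara} has the following properties.
\begin{enumerate}
\item Each element of $G\times G$ is the image of a matrix of norm at most $\ell^A$.
\item The kernel $\Theta$ is generated by matrices of norm at most $\ell^A$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take the generators of Lemma \ref{lemgenerators} with $L=N^2\ell^2$. Each element of $G\times G$ is the image of a word of length less than $|G|^2$ in these generators and their inverses. By Schreier's lemma $\Theta$ is generated by words of length less than $2|G|^2$.
\end{proof}

\section{Construction of the numerators}
\label{construction}

\subsection{Products of primes in residue classes}

The next lemma is an application of the large sieve in the manner of Linnik's work on the least quadratic non-residue; compare \cite[Section 7.4]{IK}.

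\begin{lemma}\label{lemproducts}
Let $B\geq1$ be an integer. There are $\eps>0$ and an integer $K=K(B)$ such that the following holds when $X$ is large in terms of $B$. Let $\calP_1,\dots,\calP_K$ be sets of primes up to $X$, each with at least $X^{1-\eps}$ elements. Let $L\leq X^2$ be coprime to these primes. Then there are a reduced class $\tau\bmod L$ and a set $\calE$ of at most $X^{1/2}$ primes with this property. If $m\leq X^B$ is coprime to $L$ and has no prime factor in $\calE\cup\calP_1\cup\dots\cup\calP_K$, and if $\gcd(c,m)=1$, then
\[
p_1\cdots p_K\equiv\tau\bmod L,\qquad p_1\cdots p_K\equiv c\bmod m
\]
for some $p_i\in\calP_i$.
\end{lemma}

\begin{proof}
Put $r=2(B+2)$ and $\eps=1/(20r)$, and choose $K$ with $K\eps>B+2$. Let $\Sigma_i(\chi)=\sum_{p\in\calP_i}\chi(p)$. Call a primitive character $\chi$ of conductor at most $X^{B+2}$ \emph{large} if $|\Sigma_i(\chi)|>X^{1-2\eps}$ for some $i$. Applying Fact \ref{factsieve} to $\Sigma_i(\chi)^r$ gives
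\[
\sum_\chi|\Sigma_i(\chi)|^{2r}\leq 2\,r!\,X^{2r},
\]
where the sum is over primitive characters of conductor at most $X^{B+2}$. So there are $O_B(X^{4r\eps})=O_B(X^{1/5})$ large characters. Let $\calE$ be the set of primes dividing their conductors. Then $|\calE|\leq X^{1/2}$ for large $X$.

Choose $\tau$ so that the number $Z$ of tuples with $p_1\cdots p_K\equiv\tau\bmod L$ is as large as possible. Then $Z\geq X^{K(1-\eps)-2}$. The number of tuples satisfying both congruences is
\[
\frac1{\phi(m)\phi(L)}\sum_{\chi\bmod m}\ \sum_{\psi\bmod L}\overline\chi(c)\overline\psi(\tau)\prod_{i=1}^K\Sigma_i(\chi\psi),
\]
where here $\phi$ is Euler's function. The principal character $\chi$ contributes $Z/\phi(m)\geq X^{K(1-\eps)-B-2}$. If $\chi$ is not principal, the conductor of $\chi\psi$ is divisible by a prime factor of $m$. So the primitive character inducing $\chi\psi$ is not large. It agrees with $\chi\psi$ on each $\calP_i$. These terms therefore contribute at most $X^{K(1-2\eps)}$ in absolute value, and the count is positive.
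\end{proof}

\subsection{Comparison of two denominators}

\begin{proposition}\label{propcompare}
Let $A\geq1$ be an integer. There is an effective constant $\ell_0=\ell_0(N,R,A)\geq3$ with the following property. Let $q,q'\in\calQ_R$ be distinct, with $q\equiv q'\bmod N$ and $\ell=\ell(q,q')\geq\ell_0$. Then there are $\beta\in\Q$ with denominator $\ell$ and $\delta_0\in\Pi$ such that, for every $h\in\Gamma(N^2\ell^2)$ with $\|h\|\leq\ell^A$, we have
\[
\delta\big(v_{q'}(x,y),v_q(x,y)\big)=[h^*]\,\delta_0\,[h]^{-1}
\]
for some pair $(x,y)$ admissible for $q$ and $q'$. Moreover $xy$ is squarefree and has no prime factor greater than $\ell$.
\end{proposition}

\begin{proof}
Throughout, $\ell$ is large in terms of $N$, $R$ and $A$.

\medskip
\emph{Step 1: the sets of primes.} Call a prime $p<\ell$ \emph{good} if $p\nmid Nqq'$. By the definition of $\ell$ we have $q\equiv q'\bmod p$ for every good $p$. At most $2R\ell^{1/2}$ primes less than $\ell$ divide $qq'$. So each reduced class modulo $N$ contains $\gg_N\ell/\log\ell$ good primes.

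Put $K=K(A+10)$ and $K'=K(K)$. Choose pairwise disjoint sets of good primes $\calP_1,\dots,\calP_K,\calP'_1,\dots,\calP'_{K'}$, each of size $\gg_{N,A}\ell/\log\ell$. We require $\ell p\equiv1\bmod N$ for $p\in\calP_1$, and $p\equiv1\bmod N$ for $p$ in any of the other sets.

Apply Lemma \ref{lemproducts} to the sets $\calP'_i$, with $X=\ell$, $B=K$ and $L=\ell$. We get a reduced class $\sigma\bmod\ell$ and a set of primes $\calE'$. Remove the primes of $\calE'$ from the sets $\calP_i$, which still have size $\gg\ell/\log\ell$. Now apply the lemma to the $\calP_i$, with $X=\ell$, $B=A+10$ and $L=N^2\ell$. We get a set of primes $\calE$ and a reduced class $\tau\bmod N^2\ell$, which we represent by $1\leq\tau\leq N^2\ell$. This class contains a product $p_1\cdots p_K$, so $\ell\tau\equiv1\bmod N$.

\medskip
\emph{Step 2: the choice of $\beta$ and $\delta_0$.} Choose $1\leq m_0\leq N\ell\tau$ and $j\in\Z$ with
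\begin{equation}\label{eqm0}
m_0\equiv1\bmod N\tau,\qquad qNm_0\equiv q'N(m_0+j\tau)\equiv-\sigma\bmod\ell .
\end{equation}
Since $q\not\equiv q'\bmod\ell$ we have $\ell\nmid j$. Put
\[
\beta=Nj/\ell,\qquad z_0=(Nm_0,\ell\tau).
\]
The vectors $z_0$ and $n(\beta)z_0=(N(m_0+j\tau),\ell\tau)$ are primitive and congruent modulo $N$. We set $\delta_0=\delta(n(\beta)z_0,z_0)$.

\medskip
\emph{Step 3: the choice of $x$.} Let $h$ be given. Since $hz_0\equiv z_0\bmod N^2\ell^2$, we can write
\[
hz_0=(Nm_1,\ell t_1),\qquad m_1\equiv m_0\bmod N\ell,\qquad t_1\equiv\tau\bmod N^2\ell .
\]
Here $|m_1|,|t_1|\leq\ell^{A+3}$ and $\gcd(m_1,N\ell t_1)=1$. For $i\in\Z$ we have
\[
T^{N^2\ell^2i}\,hz_0=(Nm,\ell t_1),\qquad m=m_1+N\ell^3t_1i .
\]
The integer $m$ is always coprime to $N\ell t_1$, and any other prime divides it for exactly one class of $i$. The set $\calE\cup\calP_1\cup\dots\cup\calP_K$ has at most $2\ell$ elements. By Fact \ref{factjacobsthal} we can choose $0\leq i\leq\ell^3$ so that $m$ has no prime factor in this set. Then $0<|m|\leq\ell^{A+10}$.

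By Step 1 there is a product $t=p_1\cdots p_K$, with one prime from each of $\calP_1,\dots,\calP_K$, such that
\[
t\equiv\tau\bmod N^2\ell,\qquad t\equiv t_1\bmod m .
\]
Thus $t=t_1+N^2\ell mi'$ for an integer $i'$. We put $x=\ell t$ and $k=Nm$, so that
\begin{equation}\label{eqz}
(k,x)=uhz_0,\qquad u=\begin{pmatrix}1&0\\N\ell^2i'&1\end{pmatrix}T^{N^2\ell^2i}.
\end{equation}
The two factors of $u$ are unipotent elements of $\Gamma(N\ell^2)$. Hence $u$ and $u^*$ both lie in $\Delta$.

\medskip
\emph{Step 4: the choice of $y$.} We have $t\leq\ell^K$, and $t$ has no prime factor in $\{\ell\}\cup\calE'\cup\calP'_1\cup\dots\cup\calP'_{K'}$. Also $qk$ is coprime to $t$, since $(k,x)$ is primitive. By Step 1 there is a product $y$, with one prime from each of $\calP'_1,\dots,\calP'_{K'}$, such that
\[
y\equiv\sigma\bmod\ell,\qquad y\equiv-qk\bmod t .
\]
The pair $(x,y)$ is admissible for $q$ and $q'$. The product $xy$ is squarefree, and its prime factors other than $\ell$ are good. In particular $q\equiv q'\bmod Nty$.

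Put $k'=k+Njt$, so that $(k',x)=n(\beta)(k,x)$. Modulo $t$ we have $q'k'\equiv qk\equiv-y$. The same congruences hold modulo $\ell$ by \eqref{eqm0}. Thus \eqref{eqk} holds for $(q,k)$ and for $(q',k')$, and we may take
\[
w_q(x,y)=uh\,z_0,\qquad w_{q'}(x,y)=n(\beta)uh\,z_0=u^*h^*\,n(\beta)z_0 .
\]
The proposition now follows from Lemma \ref{lemtransfer} and \eqref{eqdelta}.
\end{proof}

\section{Main results}
\label{mainresults}

We now put together the results of Sections \ref{ihara} and \ref{construction}. Let $A$ be the constant of Corollary \ref{corbounds}, and let $\ell_0=\ell_0(N,R,2A)$. We write $V_q=\{(a,q):a\in A_q\}$.

\subsection{Cusps}

\begin{proof}[Proof of Theorem \ref{thmcusps}]
Call $q\in\calQ_R$ exceptional if some element of $G$ is not the image of any $\delta(v',v)$ with $v,v'\in V_q$. These are exactly the $q$ for which the conclusion of the theorem fails. We shall show that their number is at most
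\[
2^{|G|}N\prod_{p<\ell_0}p .
\]

The primitive vectors congruent to $(1,q)$ modulo $N$ form $|G|$ orbits under $\Gamma$. Let $Z_q$ be the set of those orbits which meet $V_q$. If the bound fails, there are distinct exceptional $q$ and $q'$ with
\[
q\equiv q'\bmod N\prod_{p<\ell_0}p,\qquad Z_q=Z_{q'}.
\]
Then $\ell=\ell(q,q')\geq\ell_0$. Let $\beta$ and $\delta_0$ be as in Proposition \ref{propcompare}, and let $g\in G$ be arbitrary. By Corollary \ref{corbounds} there is $h\in\Gamma(N^2\ell^2)$ with $\|h\|\leq\ell^A$ such that $[h^*]\delta_0[h]^{-1}$ has image $g$. The proposition gives $v\in V_q$ and $v'\in V_{q'}$ such that $\delta(v',v)$ has image $g$.

Since $Z_q=Z_{q'}$, the orbit $\Gamma v'$ contains a vector $v''\in V_q$. By \eqref{eqdelta}, $\delta(v'',v)$ also has image $g$. So $q$ is not exceptional, which is a contradiction.
\end{proof}

\subsection{Integral homology}

The group $H=H_1(X_\Gamma,\Z)$ is infinite in general, so we replace the pigeonhole principle by a passage to a limit.

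\begin{proof}[Proof of Theorem \ref{thmhomology}]
Let $H_q\subset H$ be generated by the symbols $\{v,v'\}$ with $v,v'\in V_q$ and $v'\in\Gamma v$. Suppose that $H_{q_i}\neq H$ for a sequence of distinct $q_i\in\calQ_R$. By a diagonal argument we may assume that the $q_i$ are all congruent modulo $N$, and that for each prime $p$ the residue $q_i\bmod p$ is eventually equal to some $u_p$. Let $\calD$ be the set of $p$ with $u_p=0$. Then $\sum_{p\in\calD}p^{-1/2}\leq R$, so infinitely many primes lie outside $\calD$.

Let $\calA$ be the set of pairs of positive integers $x\equiv y\equiv1\bmod N$ such that $xy$ is squarefree and has no prime factor in $\calD$. Such a pair is admissible for $q_i$ when $i$ is large. By Corollary \ref{corstable} the $\Delta$-orbit of $v_{q_i}(x,y)$ is eventually constant. Call this orbit $c(x,y)$, and let $\calC$ be the set of all the $c(x,y)$. Let $H_\infty\subset H$ be generated by the symbols $\{c,c'\}$ with $c,c'\in\calC$ in the same $\Gamma$-orbit.

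The group $H_\infty$ is finitely generated, and $\calC$ meets only finitely many $\Gamma$-orbits. So there is a finite subset $\calC_0\subset\calC$ which meets each of these orbits and whose symbols generate $H_\infty$. For all large $i$ every member of $\calC_0$ meets $V_{q_i}$, and then $H_\infty\subset H_{q_i}$.

Let $\ell_i$ be the least prime $p\notin\calD$ with $p\nmid Nq_i$ and $q_i\not\equiv u_p\bmod p$. This exists for all but at most one $i$, since two distinct integers cannot be congruent modulo infinitely many primes. Also $\ell_i\to\infty$. Fix $q=q_i$, with $i$ so large that every member of $\calC_0$ meets $V_q$ and $\ell=\ell_i\geq\ell_0$. Then fix another term $q'$ of the sequence with $q'\equiv u_p\bmod p$ for all $p\leq\ell$. We have $\ell(q,q')=\ell$.

Apply Proposition \ref{propcompare} to $q$ and $q'$. Each pair $(x,y)$ that it produces lies in $\calA$, and $v'=v_{q'}(x,y)$ lies in $c(x,y)$ by Corollary \ref{corstable}. Put $v=v_q(x,y)$. If $v'\in\Gamma v$, choose $c_0\in\calC_0$ in this $\Gamma$-orbit. Then
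\begin{equation}\label{eqinHq}
\{v,v'\}=\{v,c_0\}+\{c_0,v'\}\in H_q+H_\infty=H_q .
\end{equation}

By Corollary \ref{corbounds} there is $h_0\in\Gamma(N^2\ell^2)$, of norm at most $\ell^A$, such that $\eta=[h_0^*]\delta_0[h_0]^{-1}$ lies in $\Gamma/\Delta$. Let $\theta\in\Theta$ have norm at most $\ell^A$, and take $h=\theta h_0$ in the proposition. Then
\[
\delta(v',v)=[\theta^*]\,\eta\,[\theta]^{-1},
\]
and all three factors lie in $\Gamma/\Delta$. Writing $\langle\,\cdot\,\rangle$ for the image in $H$, we get from \eqref{eqinHq} that $\langle\eta\rangle+\langle\theta^*\rangle-\langle\theta\rangle\in H_q$. The choice $\theta=1$ shows that $\langle\eta\rangle\in H_q$. So the homomorphism
\[
\Theta\to H,\qquad\theta\mapsto\langle\theta^*\rangle-\langle\theta\rangle
\]
takes a set of generators, and hence all of $\Theta$, into $H_q$.

As $H_q\neq H$, there is a prime $p$ with $H_q+pH\neq H$. The kernel $\Gamma'$ of $\Gamma\to H/pH$ contains $\Delta$ and is normal of finite index in $\Gamma(N)$. Apply Proposition \ref{propihara} to $\Gamma'$. For any class in $H/pH=\Gamma/\Gamma'$ it gives $\theta\in\Gamma(N^2\ell^2)\cap\Gamma'$ such that $\theta^*$ lies in $\Gamma$ and represents this class. Such a $\theta$ belongs to $\Theta$. Hence $H_q+pH=H$, which is a contradiction.
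\end{proof}

\subsection{Classical reformulation}
\label{classical}

Let $E/\Q$ be an elliptic curve of conductor $N$, and let $f(z)=\sum a_ne^{2\pi inz}$ be its newform. For $r\in\Q$ put
\[
\lambda(r)=2\pi i\int_{i\infty}^rf(z)\,dz,\qquad\text{so that}\qquad\lambda(-r)=\overline{\lambda(r)}.
\]
The periods of $2\pi if(z)\,dz$ over $H_1(X(N),\Z)$ form a lattice in $\C$ which is stable under complex conjugation. It is also the lattice of periods over $H_1(X_1(N),\Z)$, because $\Gamma(N)$ and $T$ generate $\Gamma_1(N)$. Define $\Omega^+,\Omega^->0$ so that its real parts form $\Omega^+\Z$ and its imaginary parts form $\Omega^-\Z$. We set
\[
[r]^+=\frac{\re\lambda(r)}{\Omega^+},\qquad[r]^-=\frac{\im\lambda(r)}{\Omega^-}.
\]
If $\gcd(q,N)=1$ then each reduced class modulo $q$ meets $A_q$. So $[b/q]^\pm-[a/q]^\pm$ is an integer whenever $\gcd(ab,q)=1$. Corollary \ref{corsymbols} and Theorem \ref{thmhomology}, the latter with $\Gamma=\Gamma(N)$, now read as follows.

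\begin{theorem}\label{thmclassical}
Fix a sign and an integer $n\geq1$. For all but finitely many $q\in\calQ_R$ coprime to $N$, the integers
\[
[b/q]^\pm-[a/q]^\pm,\qquad a,b\in(\Z/q\Z)^\times,
\]
have greatest common divisor $1$ and represent every residue class modulo $n$.
\end{theorem}

For a primitive character $\chi$ let $\tau(\chi)$ be its Gauss sum. We define
\[
\calL(E,\chi)=
\begin{cases}
\tau(\overline\chi)L(E,\chi,1)/\Omega^+&\text{if $\chi$ is even,}\\
\tau(\overline\chi)L(E,\chi,1)/(i\Omega^-)&\text{if $\chi$ is odd.}
\end{cases}
\]

\begin{proof}[Proof of Theorem \ref{thmL}]
Take $q_0(E)\geq N$ so large that the statement about the greatest common divisor in Theorem \ref{thmclassical} holds, for both signs, for all primes $q>q_0(E)$. Fix a sign and put $\nu(a)=[a/q]^\pm-[1/q]^\pm\in\Z$. For a nontrivial character $\chi$ modulo $q$, Birch's formula
\[
\tau(\overline\chi)L(E,\chi,1)=\sum_{a\bmod q}\overline\chi(a)\lambda(a/q)
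\]
shows that $\sum_a\overline\chi(a)\nu(a)=\calL(E,\chi)$ if $\chi(-1)=\pm1$. In particular $\calL(E,\chi)\in\Z[e^{2\pi i/(q-1)}]$. For nontrivial $\chi$ of the other parity the sum is zero. By orthogonality,
\[
(q-1)\big(\nu(b)-\nu(a)\big)=\sum_{\substack{\chi\neq1\\ \chi(-1)=\pm1}}\big(\chi(b)-\chi(a)\big)\calL(E,\chi).
\]
If every $\calL(E,\chi)$ in this sum lay in $\p$, then so would every $\nu(b)-\nu(a)$. This contradicts Theorem \ref{thmclassical}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS}
A.~Ash and G.~Stevens, \emph{Modular forms in characteristic $\ell$ and special values of their $L$-functions}, Duke Math. J. \textbf{53} (1986), 849--868.

\bibitem{Berger}
G.~Berger, \emph{Hecke operators on noncongruence subgroups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{319} (1994), 915--919.

\bibitem{Bettin}
S.~Bettin, \emph{On the reciprocity law for the twisted second moment of Dirichlet $L$-functions}, Trans. Amer. Math. Soc. \textbf{368} (2016).

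\bibitem{Beyl}
F.~R. Beyl, \emph{The Schur multiplicator of $SL(2,\Z/m\Z)$ and the congruence subgroup property}, Math. Z. \textbf{191} (1986), 23--42.

\bibitem{BFKMMS}
V.~Blomer, \'E.~Fouvry, E.~Kowalski, Ph.~Michel, D.~Mili\'cevi\'c and W.~Sawin, \emph{The second moment theory of families of $L$-functions}, Mem. Amer. Math. Soc. \textbf{282} (2023).

\bibitem{CDT}
F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem{CN}
P.~Constantinescu and A.~C. Nordentoft, \emph{Residual equidistribution of modular symbols and cohomology classes for quotients of hyperbolic $n$-space}, Trans. Amer. Math. Soc. \textbf{375} (2022).

\bibitem{cusp}
\emph{Cusp distribution and $\ell$-divisibility of cyclotomic $L$-values}, Preprint, 2026, arXiv:2612.21606.

\bibitem{CLT}
\emph{Fixed denominator central limit theorems}, Preprint, 2026, arXiv:2612.32020.

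\bibitem{Ihara}
Y.~Ihara, \emph{On modular curves over finite fields}, Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford Univ. Press, 1975, pp.~161--202.

\bibitem{Iwaniec}
H.~Iwaniec, \emph{On the problem of Jacobsthal}, Demonstratio Math. \textbf{11} (1978), 225--231.

\bibitem{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ., vol.~53, 2004.

\bibitem{KS}
M.~Kim and H.-S. Sun, \emph{Modular symbols and modular $L$-values with cyclotomic twists}, Preprint.

\bibitem{LS}
J.~Lee and H.-S. Sun, \emph{Dynamics of continued fractions and distribution of modular symbols}, arXiv:1902.06277.

\bibitem{MR}
B.~Mazur and K.~Rubin, \emph{Arithmetic conjectures suggested by the statistical behavior of modular symbols}, Exp. Math. \textbf{32} (2023).

\bibitem{Mennicke}
J.~Mennicke, \emph{On Ihara's modular group}, Invent. Math. \textbf{4} (1967), 202--228.

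\bibitem{Nordentoft}
A.~C. Nordentoft, \emph{A note on additive twists, reciprocity laws and quantum modular forms}, Ramanujan J. \textbf{56} (2021).

\bibitem{Ribet}
K.~A. Ribet, \emph{Congruence relations between modular forms}, Proceedings of the International Congress of Mathematicians (Warsaw, 1983), PWN, 1984, pp.~503--514.

\bibitem{Serre70}
J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $SL_2$}, Ann. of Math. (2) \textbf{92} (1970), 489--527.

\bibitem{Trees}
J.-P. Serre, \emph{Trees}, Springer-Verlag, 1980.

\bibitem{Stevens}
G.~Stevens, \emph{The cuspidal group and special values of $L$-functions}, Trans. Amer. Math. Soc. \textbf{291} (1985), 519--550.

\bibitem{Thompson}
J.~G. Thompson, \emph{Hecke operators and noncongruence subgroups}, including a letter from J.-P. Serre, Group theory (Singapore, 1987), de Gruyter, 1989, pp.~215--224.

\bibitem{Wohlfahrt}
K.~Wohlfahrt, \emph{An extension of F. Klein's level concept}, Illinois J. Math. \textbf{8} (1964), 529--535.

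\end{thebibliography}
\end{document}
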